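# Embedded Balls and Fundamental Groups of Hyperbolic $n$-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge 4$ there are finite volume hyperbolic $n$-manifolds whose fundamental groups have bounded rank and which contain arbitrarily large embedded balls. The examples come from a virtual fibering theorem that fails in dimension three. Every arithmetic hyperbolic $n$-manifold of simplest type with $n\ge4$, closed or not, has for every $k$ a finite cover whose fundamental group maps onto $\mathbb Z^k$ with finitely generated kernel.

## 1. Introduction

By Mostow–Prasad rigidity, the fundamental group of a finite volume hyperbolic manifold of dimension at least three determines the metric. One would like to know how much of the geometry is controlled by the **rank** of that group, the least size of a generating set. White [W] proved that a closed hyperbolic 3-manifold contains an essential loop whose length is bounded in terms of rank alone. The same holds in every dimension [KW], [AD], although it fails for quotients of $\mathbb H^2\times\mathbb H^2$ [Fu].

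McMullen asked whether, in dimension three, rank also bounds the radius of every ball embedded in the **convex core**, the quotient of the convex hull of the limit set (see [BS, Question 1]). A finite volume manifold is its own convex core, so in that case he asks for a short essential loop through every point. For surfaces, such a bound follows from the Gauss–Bonnet theorem. For 3-manifolds there are bounds in terms of Heegaard genus [BCW], in terms of topological type [Bo], and in terms of rank together with a lower bound on injectivity radius [BS]. Biringer and Souto deduce the last of these from a structure theorem: under those two bounds, the convex core is uniformly quasi-isometric to a metric graph with boundedly many edges.

We show that the answer to McMullen's question is negative in every higher dimension.

**Theorem 5.2.** *Let $n\ge4$.*

*(a) There is an integer $r_n$ such that, for every $R>0$, some finite volume hyperbolic $n$-manifold with $\operatorname{Rank}\pi_1\le r_n$ contains an embedded ball of radius $R$.*

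*(b) There is a complete hyperbolic $n$-manifold, with finitely generated fundamental group and positive injectivity radius, which equals its convex core and contains an embedded horoball.*

The structure theorem fails as well, already for closed manifolds.

**Corollary 5.3.** *For all $n\ge4$ and $k\ge1$ there are closed hyperbolic $n$-manifolds $M_1,M_2,\dots$, with rank bounded above and injectivity radius bounded below, such that $M_j$ is quasi-isometric to the flat torus $\mathbb R^k/j\mathbb Z^k$ with constants independent of $j$.*

Both statements follow from our main theorem.

**Theorem 5.1.** *Let $M$ be an arithmetic hyperbolic $n$-manifold of simplest type, $n\ge4$. For every $k\ge1$, a finite index subgroup of $\pi_1(M)$ maps onto $\mathbb Z^k$ with finitely generated kernel. If $k\ge n-1$, the kernel may be chosen to contain no parabolic element.*

The case $k=1$ is Kielak's virtual algebraic fibering theorem [Ki], which builds on Agol's fibering criterion [A] and applies to these manifolds by [BHW]. Explicit examples with $k=1$ appear in [JNW] and [IMM]. Kapovich and Potyagailo [KP] had earlier used fibered 3-manifolds to show that the finiteness theorems of Ahlfors and Sullivan fail in higher dimensions. In dimension three Theorem 5.1 is false for every $k\ge2$, by coherence of 3-manifold groups and [HJ]. As far as we know, its conclusion for all $k$ was not previously established for any real hyperbolic lattice.

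Here is the idea of the proof. We need a $k$-dimensional space of real characters, every nonzero member of which has vanishing first Novikov homology. We build one from totally geodesic hypersurfaces in a tower of covers, using generic coefficients. As a character moves in this space it cannot stay generic, but it degenerates along at most $k-1$ hypersurfaces at a time. Its Novikov homology still vanishes on suitable totally geodesic 3-manifolds that miss those hypersurfaces. When $n\ge4$ there are so many of these 3-manifolds that the vanishing spreads to the whole group.

Throughout, $n\ge4$ and $F\subset\mathbb R$ is a totally real number field with ring of integers $\mathcal O$. Let $V$ be an $F$-vector space with a symmetric bilinear form $\langle\ ,\ \rangle$ of signature $(n,1)$ that is positive definite under every other embedding of $F$. Fix an $\mathcal O$-lattice $L\subset V$ on which the form takes values in $\mathcal O$. The isometries of $L$ preserving the sheet $\mathbb H^n$ form a lattice $\Gamma$ [BH]. A hyperbolic manifold is **arithmetic of simplest type** if its group is commensurable with such a $\Gamma$. The forms
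$$x_1^2+\dots+x_n^2-x_0^2\qquad\text{and}\qquad x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$$
give cusped and closed examples respectively. Let $\Gamma_\nu$ be the subgroup acting trivially on $L/\nu!L$. It is torsion free for $\nu\ge3$.

Subspaces are defined over $F$ unless they are called real. They are dense among real subspaces. A subspace $U$ of signature $(d,1)$ determines a copy of $\mathbb H^d$, which we also call $U$, with sphere at infinity $\partial U$. For $d\ge2$, the elements of $\Gamma$ acting trivially on $U^\perp$ form a lattice in its isometry group [BH].

Section 2 constructs the tower of covers, and Section 3 shows that enough 3-manifolds survive the loss of $k-1$ hypersurfaces. Section 4 treats a single 3-manifold. The three results above are proved in Section 5.

## 2. Walls and Towers of Covers

This section adapts ideas of Millson [Mi], Bergeron–Haglund–Wise [BHW] and Agol [A]. We give proofs because we need a tower defined by hypersurfaces alone.

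**Proposition 2.0.** *There are finitely many spacelike vectors in $L$ such that the $\Gamma$-translates of their orthogonal hyperplanes form a family $\mathcal W$ with these properties.*

*(i) Every non-parabolic point of $\partial\mathbb H^n$ lies in arbitrarily small open round balls bounded by spheres $\partial W$, $W\in\mathcal W$.*

*(ii) If a parabolic point is placed at $\infty$ in the upper half-space model, then $\mathcal W$ contains $n-1$ vertical hyperplanes with linearly independent normals.*

**Proof.** There is a compact set $C\subset\mathbb H^n$ such that every ray ending at a non-parabolic point meets $\Gamma C$ in an unbounded set. Given a unit vector based in $C$, some hyperplane $e^\perp$ with $e\in L$ meets the corresponding geodesic at an angle greater than $\pi/4$, at distance less than $1$ from the base point. This is an open condition on the unit vector, so finitely many $e$ suffice. Their translates give (i).

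Parabolic points are represented by null vectors of $V$ and fall into finitely many orbits. Hence finitely many further vectors give (ii). $\square$

We call the members of $\mathcal W$ **walls**. Let $E$ be the set of all $e\in L$ having the same norm $\langle e,e\rangle$ as one of the chosen vectors. Those $e\in E$ for which $e^\perp$ meets a given compact set are bounded under every embedding of $F$. They are therefore finite in number, and $\mathcal W$ is locally finite. Two distinct walls **cross** if they meet in $\mathbb H^n$. A wall **separates** two others if they lie in different components of its complement.

**Lemma 2.1.** *For all large $\nu$, the group $G=\Gamma_\nu$ has the following properties.*

*(a) No element of $G$ exchanges the two sides of a wall, or moves a wall to one that crosses it.*

*(b) If $W$ is a wall, $\gamma\in G$ and $\gamma W\ne W$, then some wall $W''$ separates $W$ from $\gamma W$ and has no $G$-translate crossing $W$.*

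**Proof.** Fix a wall $W=e^\perp$. If $W''$ is disjoint from $W$, its *far side* is the open ball in $\partial\mathbb H^n$ bounded by $\partial W''$ on the side away from $W$. We claim that finitely many $\operatorname{Stab}_\Gamma(e)$-orbits of far sides cover all non-parabolic points off $\partial W$.

Each $\xi\notin\partial W$ has a neighborhood whose non-parabolic points are covered by finitely many far sides. If $\xi$ is not parabolic, use Proposition 2.0(i). If $\xi=\infty$ is parabolic, translates of the walls in Proposition 2.0(ii) bound a parallelepiped with $\partial W$ in its interior, and we use these walls.

Orthogonal projection identifies each component of $\partial\mathbb H^n-\partial W$ with $W$, on which $\operatorname{Stab}_\Gamma(e)$ acts as a lattice. Place a cusp of this lattice at $\infty$. Then $W$ is vertical, and $\Gamma$ contains translations moving $W$ to parallel walls on either side. Their far sides correspond to horoballs of $W$ at that cusp. Outside finitely many orbits of such horoballs the action is cocompact. The claim follows.

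Let $W$ run over orbit representatives. We obtain a finite list of pairs $(e,e'')$ in $E$ whose walls do not cross, and we add the pairs $(e,e)$ to the list.

Suppose $e,e'\in E$ define crossing or equal hyperplanes. Then $\langle e,e'\rangle^2\le\langle e,e\rangle\langle e',e'\rangle$ under every embedding of $F$, so $\langle e,e'\rangle$ lies in a fixed finite subset of $\mathcal O$. On the other hand,
$$\langle e,\gamma e''\rangle\equiv\langle e,e''\rangle \pmod{\nu!\,\mathcal O}\qquad(\gamma\in\Gamma_\nu).$$
For large $\nu$, therefore, the hyperplanes of $e$ and $\gamma e''$ can cross or coincide only if these two inner products are equal. Crossing is determined by the inner product and the norms, so it does not occur. Nor can $\gamma e=-e$. Since $G$ is normal in $\Gamma$, the same holds for all translates of the listed pairs. This proves (a).

For (b), choose a non-parabolic point of $\partial(\gamma W)-\partial W$. It lies on the far side of a wall $W''$ supplied by the claim. No $G$-translate of $W''$ crosses $W$, so $W''$ does not cross $\gamma W$. Hence $W''$ separates $W$ from $\gamma W$. $\square$

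Fix such a group $G$ and co-orient the walls $G$-invariantly. Put $G_0=G$. Given a finite index subgroup $G_i$, let $\mathcal W_i$ be the finite set of $G_i$-orbits of walls, and define
$$\theta_i:G_i\longrightarrow\mathbb Z^{\mathcal W_i}$$
as follows. The $w$-coordinate of $\theta_i(g)$ is the signed number of walls in the orbit $w$ that separate $x$ from $gx$, where $x$ is any point off those walls. This is an intersection number in $\mathbb H^n/G_i$, so $\theta_i$ is a homomorphism independent of $x$. Set
$$N_i=\ker\theta_i,\qquad G_{i+1}=\theta_i^{-1}\big(2\mathbb Z^{\mathcal W_i}\big).$$

All these subgroups are normal in $G$. The restriction of $\theta_i$ to $G_{i+1}$ factors through $\theta_{i+1}$, so $N_{i+1}\subset N_i\subset G_{i+1}$. The groups $G/N_0$ and $N_i/N_{i+1}$ are finitely generated free abelian. In particular, each $G/N_i$ is torsion free and polycyclic.

**Lemma 2.2.** *The intersection of the groups $G_i$ is trivial.*

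**Proof.** The normal vectors of the walls span $V$. By Lemma 2.1(a), every nontrivial element of $G$ therefore moves some wall. It suffices to show that distinct walls $W,W'$ lie in different $G_i$-orbits for large $i$. We use induction on the number of walls separating them.

We may assume $W'\in GW$. Take $W''$ from Lemma 2.1(b). Consider the finite set consisting of $W$ and the $G$-translates of $W''$ that separate $W$ from $W'$. Its members are pairwise disjoint, and any two of them are separated by fewer walls than $W$ and $W'$ are. By induction, they lie in different $G_i$-orbits for some $i$.

Suppose $\gamma\in G_i$ carries $W$ to $W'$. The walls in $G_iW''$ are disjoint from both $W$ and $W'$, and exactly one of them separates $W$ from $W'$. Computing with $x\in W$, we find that the corresponding coordinate of $\theta_i(\gamma)$ is $\pm1$. Thus $\gamma\notin G_{i+1}$. $\square$

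## 3. Graphs of Three-Dimensional Subspaces

**Definition 3.0.** A **3-space** is a subspace of signature $(3,1)$. An **axis** is a subspace $A$ of signature $(1,1)$ such that some element of infinite order in $\Gamma$ acts trivially on $A^\perp$.

Every subspace $Z$ of signature $(2,1)$ contains an axis. Indeed, take an orientation preserving hyperbolic element of the Fuchsian lattice of $Z$, and take the orthogonal complement in $Z$ of its fixed vector. In a torsion free subgroup of finite index in $\Gamma$, the stabilizer of an axis is infinite cyclic. The stabilizer of a 3-space is the fundamental group of a finite volume hyperbolic 3-manifold.

The next lemma depends on the assumption $n\ge4$.

**Lemma 3.1.** *Let $\Omega\subset\partial\mathbb H^n$ be nonempty, open and connected, and let $Y\subset V-\{0\}$ be finite. Consider the 3-spaces which have boundary in $\Omega$ and contain no vector of $Y$. Join two of them if they share an axis. This graph is nonempty and connected. Moreover, every 3-space with boundary in $\Omega$ shares an axis with one of its vertices.*

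**Proof.** Let $\mathcal G$ be the open set of real subspaces of signature $(3,1)$ with boundary in $\Omega$. Since $\dim V\ge5$, the vertices are dense in $\mathcal G$.

Fix a member of $\mathcal G$ and a basis of it consisting of timelike vectors. Choose open neighborhoods $B_1,\dots,B_4$ of the basis vectors, consisting of timelike vectors, so that every element of $B_1\times\dots\times B_4$ spans a member of $\mathcal G$. A vertex close to the fixed subspace has a basis $x_j\in B_j\cap V$. Choose $z_j\in B_j\cap V$. If $(z_1,\dots,z_4)$ lies outside a proper algebraic subset, then all the spaces
$$\operatorname{span}(z_1,\dots,z_j,x_{j+1},\dots,x_4),\qquad 0\le j\le4,$$
miss $Y$. Consecutive ones share a subspace of signature $(2,1)$, hence an axis. One choice of the $z_j$ serves for any two such vertices. It follows that all vertices in one component of $\mathcal G$ are joined by paths.

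Let $\mathcal G'\subset\mathcal G$ consist of the subspaces whose boundary lies in an open round ball contained in $\Omega$. The round 2-spheres in one ball form a connected set, and overlapping balls contain a common 2-sphere. Since $\Omega$ is connected, so is $\mathcal G'$.

Finally, let $U$ be any 3-space in $\mathcal G$. Choose $Z\subset U$ of signature $(2,1)$ which misses $Y$ and whose boundary circle lies in a round ball in $\Omega$. The members of $\mathcal G'$ containing $Z$ form a nonempty open subset of the real projective space of $V/Z$, which has positive dimension. Only finitely many of them meet $Y$. Thus $U$ shares an axis with a vertex in $\mathcal G'$, and both assertions follow. $\square$

Fix $k\ge1$. We want 3-spaces which miss $k-1$ prescribed hypersurfaces in a deep congruence cover. To treat all choices of hypersurfaces at once, we pass to a completion.

Let $\widehat L=L\otimes_{\mathbb Z}\widehat{\mathbb Z}$, viewed inside $V\otimes_{\mathbb Q}\mathbb A$ where $\mathbb A=\widehat{\mathbb Z}\otimes\mathbb Q$. Let $\widehat E$ be the closure of $E$ in $\widehat L$. It is compact and totally disconnected, and $\widehat E\cap V=E$.

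Let $S\in\widehat E^{\,k-1}$. A 3-space $U$ **avoids $S$ at level $\nu$** if $\partial U\cap\partial e^\perp=\emptyset$ for every $e\in E$ congruent modulo $\nu!$ to an entry of $S$. The condition on $e$ says that its component in $U$ is timelike. In particular, $U$ and $e^\perp$ are then disjoint in $\mathbb H^n$.

For a nondegenerate subspace $U$, write $\pi_U$ for orthogonal projection onto $U^\perp$, extended $\mathbb A$-linearly.

**Lemma 3.2.** *For each $S$ there is a finite set $Y(S)\subset V-\{0\}$ with the following properties. Let $U$ be an axis or a 3-space that misses $Y(S)$.*

*(i) If $s$ is an entry of $S$ and $s\notin V$, then $\pi_Us\notin V$.*

*(ii) If $U$ is a 3-space and $\partial U$ misses $\partial s^\perp$ for each entry $s$ lying in $V$, then $U$ avoids $S$ at some level.*

**Proof.** For each entry $s\notin V$, choose a $\mathbb Q$-linear map $\lambda:\mathbb A\to\mathbb Q$ which vanishes on $\mathbb Q$ and has $y=(1\otimes\lambda)s\ne0$. Let $Y(S)$ consist of these vectors $y$. If $\pi_Us\in V$, then $\pi_Uy=(1\otimes\lambda)\pi_Us=0$, so $y\in U$. This proves (i).

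For $e\in E$, the spheres $\partial U$ and $\partial e^\perp$ meet exactly when $\langle\pi_Ue,\pi_Ue\rangle\le\langle e,e\rangle$. The same inequality holds automatically under the other embeddings of $F$. Now $\pi_U(L)$ is a lattice in the totally definite space $U^\perp$. Hence these vectors $e$ give only a finite set $\Phi$ of pairs $(\pi_Ue,\langle e,e\rangle)$.

By (i) and the hypothesis, no entry of $S$ has its pair in $\Phi$. The pair depends continuously on the point of $\widehat L$, so the same is true on a congruence neighborhood of each entry. $\square$

We shall use the following compactness argument twice.

**Lemma 3.3.** *Let $\Lambda\le\Gamma$ be finitely generated, and let $\mathcal S\subset\widehat E^{\,k-1}$ be closed and $\Lambda$-invariant. For $S\in\mathcal S$ and $\nu\ge1$, let $X(S,\nu)$ be a graph with vertices in a fixed $\Lambda$-set. Assume:*

*(i) $X(S,\nu)$ depends only on $S$ modulo $\nu!$, increases with $\nu$, and satisfies $\lambda X(S,\nu)=X(\lambda S,\nu)$ for $\lambda\in\Lambda$;*

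*(ii) each $X(S)=\bigcup_\nu X(S,\nu)$ is nonempty and connected.*

*Then for all large $\nu$, every $X(S,\nu)$ has a component invariant under $\Lambda\cap\Gamma_\nu$.*

**Proof.** A vertex or finite path in $X(S)$ lies in some $X(S,\nu)$, and so persists for nearby $S$. Hence we can choose a vertex $v(S)\in X(S)$ which is a locally constant function of $S$. Fix a finite symmetric generating set of $\Lambda$.

By compactness, two things hold for all large $\nu$. First, $v(S)$ depends only on $S$ modulo $\nu!$. Second, $v(S)$ is joined to $\lambda v(\lambda^{-1}S)$ in $X(S,\nu)$ for every $S$ and every generator $\lambda$. Equivariance and induction on word length extend the second statement to all $\lambda\in\Lambda$. For $\lambda\in\Lambda\cap\Gamma_\nu$, it says that $v(S)$ is joined to $\lambda v(S)$. $\square$

Exhaust the set of all axes and 3-spaces by sets $\mathcal P_1\subset\mathcal P_2\subset\cdots$, each a finite union of $\Gamma$-orbits. From now on, $X(S,\nu)$ denotes the following graph. Its vertices are the 3-spaces in $\mathcal P_\nu$ that avoid $S$ at level $\nu$. Two vertices are joined if they share an axis in $\mathcal P_\nu$.

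A path in this graph cannot get across a hyperplane that it is required to avoid, so we add more edges. Form $X^+(S,\nu)$ by also joining two vertices whenever their components in $X(S,\nu)$ are both preserved by a single infinite order element of $\Gamma_\nu$ that stabilizes an axis in $\mathcal P_\nu$. Both families of graphs satisfy condition (i) of Lemma 3.3. To see that $X^+$ increases with $\nu$, replace the element by a power.

**Proposition 3.4.** *For all large $\nu$, every graph $X^+(S,\nu)$ has a $\Gamma_\nu$-invariant component.*

**Proof.** By Lemma 3.3 with $\Lambda=\Gamma$, it suffices to show that each $X^+(S)$ is nonempty and connected.

The entries $s$ of $S$ that lie in $V$ determine finitely many spheres $\partial s^\perp$. Call the components of their complement *cells*. Every vertex has its boundary in a cell. By Lemmas 3.1 and 3.2, each cell carries vertices, and those carried by one cell are joined by paths in $X(S)$. Intersections of distinct spheres have codimension at least two. It is therefore enough to connect the two cells on either side of a point $\xi$ lying on just one of the spheres, say $\partial e^\perp$.

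Choose an open round ball $\Delta\ni\xi$ which is invariant under reflection in $e^\perp$ and misses the other spheres. As $\dim e^\perp\ge4$, there is a subspace of $e^\perp$ of signature $(2,1)$ that misses $Y(S)$ and has boundary in $\Delta$. Choose an axis $A$ in it, and an element $g\in\Gamma$ of infinite order acting trivially on $A^\perp$. The circle $C=\partial(A\oplus Fe)$ meets $\partial e^\perp$ orthogonally at two points of $\Delta$, so $C\subset\Delta$.

Let $\mathcal S$ be the closure of $\langle g\rangle S$. We construct $g$-invariant open sets, one in each of the two cells, which miss all the spheres of all members of $\mathcal S$.

Each point of $\partial\mathbb H^n-\partial A$ is uniquely represented by a real null vector $x+z$, where $x$ is a future timelike unit vector in $A$ and $z$ is a unit vector in $A^\perp$. The two arcs of $C-\partial A$ are given by $z=\pm\hat e$, where $\hat e=e/\sqrt{\langle e,e\rangle}$.

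Let $s\in V$ be an entry of $S$ not proportional to $e$. Write $s=a+b$ with $a\in A$ and $b\in A^\perp$. Its sphere misses $C$, so its component in $A\oplus Fe$ is timelike. Thus the inequality
$$\langle b,z\rangle^2<-\langle a,a\rangle\tag{1}$$
holds for $z=\pm\hat e$. Choose connected open neighborhoods $Z_\pm$ of $\pm\hat e$ in the unit sphere of $A^\perp$ on which $\langle e,z\rangle\ne0$ and (1) holds for every such $s$. The points $x+z$ with $z\in Z_\pm$ form connected, open, $g$-invariant sets $\Omega_\pm$.

Now let $s'\in V$ be an entry of some $S'\in\mathcal S$, and let $s$ be the corresponding entry of $S$. Then $s$ and $s'$ have the same norm, and $\pi_As'=\pi_As$. Lemma 3.2(i) gives $s\in V$. If $s$ is proportional to $e$, then $g$ fixes $s$, so $s'=s$ and its sphere misses $\Omega_\pm$. Otherwise $s'=a'+b$ with $a'\in A$ and $\langle a',a'\rangle=\langle a,a\rangle<0$. The reverse Cauchy–Schwarz inequality gives $\langle a',x\rangle^2\ge-\langle a,a\rangle$. By (1), $\langle s',x+z\rangle\ne0$ on $\Omega_\pm$.

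So $\Omega_\pm$ miss all the spheres of $S'$. They contain the two arcs of $C-\partial A$, and hence lie in the two given cells.

Let $X_\pm(S',\nu)$ be the subgraph of $X(S',\nu)$ spanned by the vertices with boundary in $\Omega_\pm$. By Lemmas 3.1 and 3.2, each $X_\pm(S')$ is nonempty and connected. Apply Lemma 3.3 with $\Lambda=\langle g\rangle$. For large $\nu$, both $X_+(S,\nu)$ and $X_-(S,\nu)$ have a component invariant under $\langle g\rangle\cap\Gamma_\nu$. The components of $X(S,\nu)$ containing them are invariant too. Once $A\in\mathcal P_\nu$, they are joined in $X^+(S,\nu)$. $\square$

## 4. The Case of a Single Subspace

Let $\Lambda$ be a finitely generated group and $\chi:\Lambda\to\mathbb R$ a nonzero homomorphism. The **Novikov ring** $\mathcal N_\chi$ consists of the formal rational combinations of elements of $\Lambda$ whose support contains only finitely many elements below any given value of $\chi$. We use two standard results about the Bieri–Neumann–Strebel invariant $\Sigma(\Lambda)$, a subset of $\operatorname{Hom}(\Lambda,\mathbb R)-\{0\}$ invariant under positive scaling.

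**(S1)** The set $\Sigma(\Lambda)$ is open. The kernel of a homomorphism from $\Lambda$ to an abelian group is finitely generated if and only if every nonzero character vanishing on that kernel lies in $\Sigma(\Lambda)$ [BNS].

**(S2)** With the appropriate sign convention, $\chi\in\Sigma(\Lambda)$ if and only if $H_1(\Lambda;\mathcal N_\chi)=0$. This is Sikorav's theorem [Si]; see [Ki] or [Fi] for rational coefficients.

Call a subgroup $H\le\Lambda$ **$\chi$-acyclic** if $H_0(H;\mathcal N_\chi)=H_1(H;\mathcal N_\chi)=0$. This property is invariant under conjugation in $\Lambda$. The following argument is well known; compare [MMV].

**Lemma 4.0.** *Suppose $H\le\Lambda$ acts on a nonempty connected graph. If all vertex stabilizers are $\chi$-acyclic and $\chi$ is nonzero on every edge stabilizer, then $H$ is $\chi$-acyclic.*

**Proof.** Replace each edge by two oppositely oriented edges, so that there are no inversions, and call the graph $X$. If $\chi(g)\ne0$ then $1-g$ is a unit in $\mathcal N_\chi$. So $H_0$ vanishes for every edge stabilizer. The spectral sequence of the action [Br, VII.7] gives $H^H_j(X;\mathcal N_\chi)=0$ for $j=0,1$. Since $X$ is connected, these groups map onto $H_j(H;\mathcal N_\chi)$. $\square$

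Return to the tower of Section 2. Let $H$ be the stabilizer in $G$ of an axis or a 3-space, and put
$$H_m=H\cap G_m,\qquad P_{-1}=H,\qquad P_i=H\cap N_i\quad(i\ge0).$$
An **order** on an abelian group means a translation invariant total order. An order on $H_m/P_m$ is **lexicographic** if all the subgroups $(H_m\cap P_i)/P_m$, $i\le m$, are convex.

**Proposition 4.1.** *The following holds for all large $m$. For every lexicographic order on $H_m/P_m$ there is a nonempty finite set $\Pi$ of positive elements with this property: if $\chi:G_m\to\mathbb R$ vanishes on $N_m$ and is positive on $\Pi$, then $H_m$ is $\chi$-acyclic.*

This is a version of Kielak's theorem, and the proof follows his method [Ki]; see also the treatment by orders in [OS]. We need a single $m$ to work for all orders, and we may use only characters coming from walls. We therefore give the argument in full.

By Lemma 2.2, $G$ is residually torsion free polycyclic. By theorems of Schick [Sc] and Linnell [Li], $\mathbb QG$ embeds in its Linnell skew field $\mathcal D(G)$. For $J\le G$, let $\mathcal D(J)$ be the skew subfield generated by $\mathbb QJ$. We use two facts (see [Lu, Chapter 10] and [Ki]).

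**(D1)** Elements of $G$ in distinct right cosets of $J$ are linearly independent over $\mathcal D(J)$.

**(D2)** The dimension of $H_p(J;\mathcal D(J))$ is the $p$-th $L^2$-Betti number of $J$.

For $J=H$ all these numbers are zero, since $H$ is infinite cyclic or the group of a finite volume hyperbolic 3-manifold [Lu, Theorem 4.1].

Suppose $N$ is normal in $J$. By (D1), the ring $\mathcal D(N)J$ is a crossed product of $\mathcal D(N)$ with $J/N$. If $J/N$ is finite, this ring is a finite dimensional domain over $\mathcal D(N)$, so it equals $\mathcal D(J)$.

If $J/N$ is finitely generated free abelian, it is a twisted Laurent polynomial ring, with Ore field of fractions $\mathcal D(J)$. Given an order on $J/N$, it embeds in the Malcev–Neumann skew field of series with well-ordered support. So each $x\in\mathcal D(J)$ has an **expansion**
$$x=\sum_{a\in J/N}x_ah_a,\qquad x_a\in\mathcal D(N),$$
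where $h_a$ represents $a$. We call $x_ah_a$ a **term** and $x_a$ its **coefficient**. The **leading** term is the nonzero term with $a$ least. Expansions have the following properties.

**(E1)** A fixed $x\ne0$ has only finitely many leading terms as the order varies. For each order, its support lies in finitely many translates of a monoid generated by finitely many positive elements.

To see this, write $x=pq^{-1}$ with Laurent polynomials $p,q$, and expand $q^{-1}$ as a geometric series.

**(E2)** Expansions are compatible with conjugation and with passage to subgroups of $J$. They are also compatible with refinement. That is, suppose $N'\le N$, the group $J/N'$ is finitely generated free abelian and ordered, and $N/N'$ is convex. Then the expansion over $J/N'$ is obtained by expanding each term of the expansion over $J/N$.

In each case we are comparing two homomorphisms of skew fields that agree on the group ring, and hence agree everywhere.

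For $-1\le i\le m$, define $R^m_i\subset\mathcal D(P_i)$ by downward induction. Put $R^m_m=\mathbb QP_m$. Let $R^m_{i-1}$ consist of the elements all of whose coefficients lie in $R^m_i$, for every order on $P_{i-1}/P_i$. Inductively, $R^m_i$ is a ring which contains $\mathbb QP_i$ and is normalized by $H$. Also $R^m_i\subset R^m_{i-1}$ and $R^m_i\subset R^{m+1}_i$. Put $R_i=\bigcup_mR^m_i$.

**Lemma 4.2.** $R_{-1}=\mathcal D(H)$.

**Proof.** We first show:

$(*)$ If $0\ne x\in R_{i-1}$ and all its leading coefficients are units of $R_i$, then $x$ is a unit of $R_{i-1}$.

By (E1), there is one $m$ such that $x\in R^m_{i-1}$ and the inverses of all its leading coefficients lie in $R^m_i$. Given an order, write $x=x_0(1-y)$, where $x_0$ is the leading term. Then $y$ has positive support, and $x^{-1}=\sum_{j\ge0}y^jx_0^{-1}$. Each coefficient of this series is a finite sum of elements of $R^m_i$. This proves $(*)$.

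Next, every nonzero $x\in\mathbb QP_i$ is a unit of $R_i$. We prove this for all $i$ together, by induction on the size of the support. The case of one element is clear. Otherwise, multiply by a group element so that the support contains $1$. Since $\bigcap P_j=1$, there is a largest $j\ge i$ with the support contained in $P_j$. The leading coefficients over $P_j/P_{j+1}$ have smaller support, so they are units of $R_{j+1}$. By $(*)$, $x$ is a unit of $R_j\subset R_i$.

Now fix $m$. Downward induction from $i=m$, using $(*)$, shows that every nonzero element of $R^m_i$ is a unit of $R_i$. Thus $R_{-1}$ is a skew field containing $\mathbb QH$. $\square$

Let $\mathcal T_m\subset\mathcal D(H_m)$ consist of the elements whose coefficients lie in $\mathbb QP_m$ for every lexicographic order on $H_m/P_m$. It is a ring containing $\mathbb QH_m$ and normalized by $H$. Hence $\mathcal T_mH=\bigoplus_t\mathcal T_mt$ is a subring of $\mathcal D(H)=\bigoplus_t\mathcal D(H_m)t$, where $t$ runs over coset representatives.

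**Lemma 4.3.** $R^m_{-1}\subset\mathcal T_mH$.

**Proof.** We show $R^m_i\subset\mathcal T_mH$ by downward induction, the case $i=m$ being clear. Let $x\in R^m_{i-1}$, and write
$$x=\sum_tx_tt,\qquad x_t\in\mathcal D(P_{i-1}\cap H_m),$$
where $t$ runs over representatives of the cosets of $P_{i-1}\cap H_m$ in $P_{i-1}$.

Fix a lexicographic order. It induces an order on $(P_{i-1}\cap H_m)/(P_i\cap H_m)$. This group has finite index in $P_{i-1}/P_i$, so the order extends uniquely to the larger group. Expand $x$ and the $x_t$ in these orders.

Each term of $x$ has the form $\sum_ty_tt$, where $y_t\in\mathcal D(H_m)$ is zero or a term of $x_t$. Every term of every $x_t$ occurs in this way. By the inductive hypothesis, the terms of $x$ lie in $\mathcal T_mH$. By (D1), all the $y_t$ then lie in $\mathcal T_m$.

By (E2), the expansion of $x_t$ over $H_m/P_m$ is obtained by expanding these terms. Its coefficients therefore lie in $\mathbb QP_m$. The lexicographic order was arbitrary, so $x_t\in\mathcal T_m$. $\square$

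**Proof of Proposition 4.1.** Let $C_2\to C_1\to C_0$ be the complex of free $\mathbb QH$-modules given by a finite presentation of $H$. By (D2), after tensoring with $\mathcal D(H)$ there are linear maps $s_0,s_1$ with
$$\partial s_0=1,\qquad \partial s_1+s_0\partial=1.\tag{2}$$
By Lemmas 4.2 and 4.3, their matrix entries lie in $\mathcal T_mH$ for all large $m$. Now
$$\mathcal D(H)\otimes_{\mathbb QH}C_*=\mathcal D(H_m)\otimes_{\mathbb QH_m}C_*.$$
In the bases over $\mathbb QH_m$ given by coset representatives, $s_0$ and $s_1$ are finite matrices over $\mathcal T_m$.

Fix a lexicographic order and expand their entries. By (E1), all the supports lie in finitely many translates of the monoid generated by one finite set $\Pi$ of positive elements. For large $m$ the torsion free group $H/P_m$ is nontrivial. Then $H_m/P_m$ is nontrivial too, and we may take $\Pi$ nonempty.

If $\chi$ is positive on $\Pi$, each expansion has only finitely many terms below any given value of $\chi$. Each term lies in $\mathbb QH_m$. Thus the expansions are elements of $\mathcal N_\chi$. Multiplication in both series rings is formal convolution, so (2) holds over $\mathcal N_\chi$. Hence $H_m$ is $\chi$-acyclic. $\square$

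## 5. Proof of the Main Theorem

Fix $k$. Choose $\nu\ge3$ so large that Lemma 2.1 and Proposition 3.4 both hold. Put $G=\Gamma_\nu$ and form the tower of Section 2.

**Proposition 5.0.** *For all large $m$ there is a homomorphism $\Psi:G_m\to\mathbb R^k$ such that $u\cdot\Psi\in\Sigma(G_m)$ for every unit vector $u\in\mathbb R^k$.*

**Proof.** The set $\mathcal P_\nu$ has finitely many $G$-orbits, and the groups $G_i$ and $N_i$ are normal in $G$. So for all large $m$, Proposition 4.1 holds for the stabilizer of every member of $\mathcal P_\nu$. Fix such an $m$.

Let $I$ be the disjoint union of $\mathcal W_0,\dots,\mathcal W_m$. Choose vectors $v_w\in\mathbb R^k$, $w\in I$, whose coordinates are algebraically independent over $\mathbb Q$. On $G_m$ define
$$\Psi_i(g)=\sum_{w\in\mathcal W_i}\theta_i(g)_w\,v_w,\qquad \Psi^\epsilon=\sum_{i=0}^m\epsilon^i\Psi_i .$$
Fix a unit vector $u$. We show that $u'\cdot\Psi^\epsilon\in\Sigma(G_m)$ whenever $(u',\epsilon)$ is close enough to $(u,0)$ and $\epsilon>0$. By compactness of the unit sphere, this proves the proposition.

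Consider the space of rational relations
$$\Big\{c\in\mathbb Q^I:\ \sum_wc_w\,(u\cdot v_w)=0\Big\}.$$
Its dimension is at most $k-1$. Indeed, $k$ independent relations would give $k$ vectors $\sum_wc_wv_w$ orthogonal to $u$. Their determinant would vanish, although it is a nonzero rational polynomial in the coordinates of the $v_w$.

Hence there is a set $I_0\subset I$ of at most $k-1$ indices such that every relation vanishing on $I_0$ is zero. Choose $S\in E^{k-1}$ to include a normal vector of one wall from each orbit in $I_0$.

Call $U\in\mathcal P_\nu$ *clear* if, for every $i\le m$ and every $h\in\operatorname{Stab}_{G_m}(U)$, the coordinates of $\theta_i(h)$ indexed by $I_0$ vanish. The clear subspaces form finitely many $G_m$-orbits. Let $U$ be clear, with $H=\operatorname{Stab}_G(U)$. For $h\in H_m$, the choice of $I_0$ gives
$$u\cdot\Psi_i(h)=0\iff\theta_i(h)=0.$$
Declare $h$ positive if the first nonzero number among $u\cdot\Psi_0(h),\dots,u\cdot\Psi_m(h)$ is positive. This defines a lexicographic order on $H_m/P_m$.

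Let $\Pi$ be the finite set that Proposition 4.1 provides for this order. For $h\in\Pi$, let $i$ be least with $\theta_i(h)\ne0$. The vectors $\Psi_j(h)$ with $j<i$ are zero, so
$$u'\cdot\Psi^\epsilon(h)=\epsilon^i\big(u'\cdot\Psi_i(h)+O(\epsilon)\big).$$
This is positive for $(u',\epsilon)$ near $(u,0)$ with $\epsilon>0$. Impose these finitely many conditions for one clear subspace in each orbit, and put $\chi=u'\cdot\Psi^\epsilon$. Then the stabilizer in $G_m$ of every clear subspace is $\chi$-acyclic, and $\chi$ is nonzero on it.

Let $Z$ be a component of $X(S,\nu)$. The union of its 3-spaces is a connected subset of $\mathbb H^n$ that misses every wall in the orbits $I_0$. So if $h\in G_m$ has a nonzero power preserving $Z$, the $I_0$-coordinates of every $\theta_i(h)$ vanish. It follows that all vertices of $X(S,\nu)$ are clear, and so are all axes used to define edges of $X(S,\nu)$ or $X^+(S,\nu)$. The stabilizer of an axis is infinite cyclic, so $\chi$ is nonzero on every nontrivial element of $G_m$ stabilizing a clear axis.

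We now apply Lemma 4.0 twice. First, $\operatorname{Stab}_{G_m}(Z)$ acts on $Z$ with $\chi$-acyclic vertex stabilizers. An edge given by an axis $A$ is fixed by the elements of $G_m$ acting trivially on $A^\perp$, and $\chi$ is nonzero on that group. Thus $\operatorname{Stab}_{G_m}(Z)$ is $\chi$-acyclic.

Second, take the $G$-invariant component of $X^+(S,\nu)$ given by Proposition 3.4. Collapse each component $Z$ of $X(S,\nu)$ inside it to a vertex, and merge parallel edges. The group $G_m$ acts on the resulting connected graph with $\chi$-acyclic vertex stabilizers. By the definition of $X^+$, each edge is fixed by a nontrivial element of $G_m$ that stabilizes a clear axis. Hence $G_m$ is $\chi$-acyclic, and $\chi\in\Sigma(G_m)$ by (S2). $\square$

**Theorem 5.1.** *Let $M$ be an arithmetic hyperbolic $n$-manifold of simplest type, $n\ge4$. For every $k\ge1$, a finite index subgroup of $\pi_1(M)$ maps onto $\mathbb Z^k$ with finitely generated kernel. If $k\ge n-1$, the kernel may be chosen to contain no parabolic element.*

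**Proof.** A homomorphism with these properties restricts to another such homomorphism on any finite index subgroup. So it suffices to find one on some $G_m$.

Since $\Sigma(G_m)$ is open and the unit sphere is compact, the maps $\Psi$ satisfying Proposition 5.0 form a nonempty open subset of $\operatorname{Hom}(G_m,\mathbb R^k)$. Choose one with rational values. No $u\cdot\Psi$ is zero, so the image of $\Psi$ spans $\mathbb R^k$ and is isomorphic to $\mathbb Z^k$. Every nonzero character vanishing on the kernel is a positive multiple of some $u\cdot\Psi$. By (S1), the kernel is finitely generated.

Now suppose there are cusps and $k\ge n-1$. Let $Q\cong\mathbb Z^{n-1}$ be the group of translations in $G$ at a parabolic point. Since $G/N_i$ is torsion free, the groups $Q\cap N_i$ form a decreasing chain of direct summands of $Q$. Their intersection is trivial, so they are trivial for large $i$. There are finitely many conjugacy classes of such groups $Q$. We may therefore take $m$ so large that $\theta_m$ is injective on every $Q\cap G_m$.

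These subgroups then span finitely many $(n-1)$-dimensional subspaces of $H_1(G_m;\mathbb R)$. The linear maps to $\mathbb R^k$ that are injective on each of these subspaces form a dense open set. We choose our rational $\Psi$ in that set as well. Every parabolic element of $G_m$ has a power which is a nontrivial translation, so none lies in the kernel. $\square$

**Theorem 5.2.** *Let $n\ge4$.*

*(a) There is an integer $r_n$ such that, for every $R>0$, some finite volume hyperbolic $n$-manifold with $\operatorname{Rank}\pi_1\le r_n$ contains an embedded ball of radius $R$.*

*(b) There is a complete hyperbolic $n$-manifold, with finitely generated fundamental group and positive injectivity radius, which equals its convex core and contains an embedded horoball.*

**Proof.** Apply Theorem 5.1, with $k=n-1$, to a cusped manifold. We obtain a torsion free lattice $\Lambda$ and a surjection $\Psi:\Lambda\to\mathbb Z^{n-1}$ whose kernel $K$ is finitely generated and has no parabolics.

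The group $K$ is a nontrivial normal subgroup of a lattice, so its limit set is all of $\partial\mathbb H^n$. Thus $\mathbb H^n/K$ equals its convex core. Every nontrivial element of $K$ is loxodromic, with translation length at least the length of the shortest closed geodesic in $\mathbb H^n/\Lambda$. Hence the injectivity radius of $\mathbb H^n/K$ is positive.

Choose a horoball $\mathcal B$ at a parabolic point of $\Lambda$ which is disjoint from its translates by all elements not fixing that point. The stabilizer of the point meets $K$ trivially, so $\mathcal B$ embeds in $\mathbb H^n/K$. This proves (b).

For (a), put $\Lambda_j=\Psi^{-1}(j\mathbb Z^{n-1})$. This lattice is generated by $K$ and $n-1$ further elements, so its rank is at most $r_n=\operatorname{Rank}K+n-1$. Take a closed ball of radius $R$ in $\mathcal B$. Only finitely many nontrivial elements of $\Lambda$ fail to move it off itself, and none of them lies in $K$. For large $j$ none of them lies in $\Lambda_j$. The ball then embeds in $\mathbb H^n/\Lambda_j$. $\square$

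**Corollary 5.3.** *For all $n\ge4$ and $k\ge1$ there are closed hyperbolic $n$-manifolds $M_1,M_2,\dots$, with rank bounded above and injectivity radius bounded below, such that $M_j$ is quasi-isometric to the flat torus $\mathbb R^k/j\mathbb Z^k$ with constants independent of $j$.*

**Proof.** Apply Theorem 5.1 to a closed manifold, obtaining $\Psi:\Lambda\to\mathbb Z^k$ with finitely generated kernel $K$. Put $M_j=\mathbb H^n/\Psi^{-1}(j\mathbb Z^k)$. Its rank is at most $\operatorname{Rank}K+k$, and its injectivity radius is at least that of $M_1$.

The group $\mathbb Z^k$ acts freely, properly and cocompactly on both $\mathbb H^n/K$ and $\mathbb R^k$. By the Švarc–Milnor lemma there is an equivariant quasi-isometry between these spaces. It descends to the quotients by $j\mathbb Z^k$ with the same constants. $\square$

**Remarks.** For $k\ge2$, the manifolds $M_j$ are not uniformly quasi-isometric to graphs with boundedly many edges. Their diameter grows like $j$, while at any fixed scale they contain on the order of $j^k$ separated points.

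The manifolds in Theorem 5.2(a) have cusps, and we do not know whether closed examples exist. Our construction cannot give them, because a nontrivial normal subgroup of a cocompact lattice supplies a loop of bounded length through every point.

## References

[A] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008), 269–284.

[AD] G. Avramidi and T. Delzant, *Group rings and hyperbolic geometry*, arXiv:2309.16791.

[BCW] D. Bachman, D. Cooper and M. E. White, *Large embedded balls and Heegaard genus in negative curvature*, Algebr. Geom. Topol. 4 (2004), 31–47.

[BH] A. Borel and Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. 75 (1962), 485–535.

[BHW] N. Bergeron, F. Haglund and D. T. Wise, *Hyperplane sections in arithmetic hyperbolic manifolds*, J. London Math. Soc. 83 (2011), 431–448.

[BNS] R. Bieri, W. D. Neumann and R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987), 451–477.

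[Bo] B. H. Bowditch, *An upper bound for injectivity radii in convex cores*, Groups Geom. Dyn. 7 (2013), 109–126.

[Br] K. S. Brown, *Cohomology of Groups*, Springer, New York, 1982.

[BS] I. Biringer and J. Souto, *Thick hyperbolic 3-manifolds with bounded rank*, arXiv:1708.01774.

[Fi] S. P. Fisher, *Improved algebraic fibrings*, Compos. Math. 160 (2024).

[Fu] K. Fujiwara, *Finite covers of a product of surfaces with bounded rank and arbitrarily large systole*, arXiv:2609.21952.

[HJ] J. Hempel and W. Jaco, *Fundamental groups of 3-manifolds which are extensions*, Ann. of Math. 95 (1972), 86–98.

[IMM] G. Italiano, B. Martelli and M. Migliorini, *Hyperbolic manifolds that fibre algebraically up to dimension 8*, J. Inst. Math. Jussieu 23 (2024).

[JNW] K. Jankiewicz, S. Norin and D. T. Wise, *Virtually fibering right-angled Coxeter groups*, J. Inst. Math. Jussieu 20 (2021).

[Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020), 451–486.

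[KP] M. Kapovich and L. Potyagailo, *On the absence of finiteness theorems of Ahlfors and Sullivan for Kleinian groups in higher dimensions*, Siberian Math. J. 32 (1991), 227–237.

[KW] I. Kapovich and R. Weidmann, *Nielsen methods and groups acting on hyperbolic spaces*, Geom. Dedicata 98 (2003), 95–121.

[Li] P. A. Linnell, *Division rings and group von Neumann algebras*, Forum Math. 5 (1993), 561–576.

[Lu] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory*, Springer, Berlin, 2002.

[Mi] J. J. Millson, *On the first Betti number of a constant negatively curved manifold*, Ann. of Math. 104 (1976), 235–247.

[MMV] J. Meier, H. Meinert and L. VanWyk, *Higher generation subgroup sets and the $\Sigma$-invariants of graph groups*, Comment. Math. Helv. 73 (1998), 22–44.

[OS] B. Okun and K. Schreve, *Orders and fibering*, preprint, 2024.

[Sc] T. Schick, *Integrality of $L^2$-Betti numbers*, Math. Ann. 317 (2000), 727–750; erratum, 322 (2002), 421–422.

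[Si] J.-C. Sikorav, *Homologie de Novikov associée à une classe de cohomologie réelle de degré un*, Thèse, Université Paris-Sud, 1987.

[W] M. E. White, *Injectivity radius and fundamental groups of hyperbolic 3-manifolds*, Comm. Anal. Geom. 10 (2002), 377–395; arXiv:math/0104191.
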